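\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\title{\sffamily\bfseries The $16$-rank of $\Q(\sqrt{-p})$:\\ linear patterns and power savings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Koymans proved that $16$ divides the class number of $\Q(\sqrt{-p})$ for half of the primes $p$ for which $8$ does. We show that these events are independent along every system of linear forms of finite complexity, and that they are uncorrelated with all nilsequences, with a power saving. We also reduce the error term in Koymans's theorem to $O(X^{5/6+\epsilon})$. All results are unconditional.
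\end{abstract}

\section{Introduction}
Let $p$ be a prime and write $h(-p)$ for the class number of $\Q(\sqrt{-p})$. The $2$-part of the class group is cyclic by genus theory, so it is determined by the power of $2$ dividing $h(-p)$. Divisibility by $2$, $4$ and $8$ is equivalent to the complete splitting of $p$ in $\Q(i)$, $\Q(\zeta_8)$ and $\Q(\zeta_8,\sqrt{1+i})$ respectively. Cohn and Lagarias \cite{CL} conjectured that such a \emph{governing field} exists for every power of $2$, but none has been found for $16$.

Density results for the $16$-rank rest instead on Vinogradov's method, in the form developed in \cite{FI,FIMR}. Milovic \cite{Mi} and Koymans and Milovic \cite{KM2} treated the fields $\Q(\sqrt{-2p})$ in this way. To describe what is known for $\Q(\sqrt{-p})$, put
\[
e_p:=\begin{cases}1&\text{if }h(-p)\equiv0\bmod16,\\-1&\text{if }h(-p)\equiv8\bmod16,\end{cases}
\]
and put $e_n:=0$ for all other integers $n$, prime or not. Koymans and Milovic \cite{KM1} obtained a small power saving in $\sum_{p\le X}e_p$ under a conjecture on short character sums. Koymans \cite{K} then proved unconditionally that
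\begin{equation}\label{eK}
\sum_{p\le X}e_p\ll X\exp\left(-(\log X)^{0.1}\right),
\end{equation}
so that the primes with $16\mid h(-p)$ have density $1/16$. We know of no sharper unconditional bound in the literature.

We strengthen this theorem in two directions. The first is a joint distribution result, whose case $k=m=1$ is the density theorem.

\begin{theorem}\label{tLinear}
Fix non-zero linear forms $\psi_1,\dots,\psi_k:\Z^m\to\Z$, no two of them proportional. There is $\theta>0$ such that, for all integers $b_j$ with $|b_j|\le X$, all signs $s_j\in\{\pm1\}$ and all convex sets $\mathcal K\subseteq[-X,X]^m$,
\begin{multline*}
|\{n\in\mathcal K\cap\Z^m: e_{\psi_j(n)+b_j}=s_j\text{ for all }j\}|\\
=2^{-k}\,|\{n\in\mathcal K\cap\Z^m: e_{\psi_j(n)+b_j}\ne0\text{ for all }j\}|+O\left(X^m\exp(-(\log X)^\theta)\right).
\end{multline*}
\end{theorem}

The right hand side counts constellations of primes that split in $\Q(\zeta_8,\sqrt{1+i})$. Asymptotic formulas for such counts are due to Kane \cite{Ka} for a single equation and to Frei, K\"onig and Tinkov\'a \cite{FKT} in general. Hence we get an asymptotic formula for every prescribed pattern of signs. For example, every large integer congruent to $3$ modulo $8$ is a sum of three primes with $16\mid h(-p)$.

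The second direction is the error term.

\begin{theorem}\label{tPower}
For every $\epsilon>0$ we have
\[
\sum_{p\le X}e_p\ll_\epsilon X^{5/6+\epsilon}.
\]
\end{theorem}

Theorem \ref{tLinear} will be deduced from the following twisted estimate. Our terminology for nilsequences and Gowers norms is that of \cite{LSS1,LSS2}.

\begin{theorem}\label{tNil}
Let $\Phi$ be a polynomial nilsequence of degree $s$ and dimension $d$, bounded by $1$, whose complexity and Lipschitz constant are at most $A$. Then, for some $\delta=\delta(s,d)>0$,
\[
\sum_{p\le X}e_p\Phi(p)\ll_{s,d,A}X^{1-\delta}.
\]
Moreover, for every $s\ge1$ there is $\theta>0$ with $\|e\|_{U^{s+1}[X]}\ll_s\exp(-(\log X)^\theta)$.
\end{theorem}

\begin{cor}\label{cGaps}
For every $m$ there is $H$ such that infinitely many disjoint intervals of length $H$ contain $m$ primes with $16\mid h(-p)$.
\end{cor}

Like \cite{K}, we start from the criterion of Leonard and Williams \cite{LW}, which involves a quadratic and a quartic symbol. Koymans found a partial cancellation between the two. We show that their product is, up to a congruence condition, a \emph{single} quadratic symbol over $\Z[\sqrt{-2}]$. It is the analogue of the Jacobi--Kubota symbol of Friedlander and Iwaniec \cite{FI}, and it is periodic in one of its two arguments.

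For Theorem \ref{tPower} we combine this periodicity with Poisson summation and the quadratic large sieve \cite{HB1,GL}. The outline, and the exponent $5/6$, are familiar from work on Gauss sums at primes \cite{HB2,DR,DDHL}. For Theorem \ref{tNil} we cut each sum into very short progressions on which $\Phi$ is almost constant \cite{LSS2}. These are much too short for the Burgess bound. We treat them on average, using high moments in the manner of Davenport and Erd\H{o}s and Linnik's device of raising a character sum to a large power before applying the large sieve. The passage to linear patterns follows Green and Tao \cite{GT}, with the inverse theorem of Leng, Sah and Sawhney \cite{LSS1}.

We prove nothing about divisibility by $32$, and we do not rule out a governing field for $16$; for a conditional result see \cite{KM3}. Nor do we claim that $5/6$ is optimal. To lower it by our method one would have to beat the large sieve for products of three ideals of norm about $X^{1/3}$, which we have been unable to do.

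\section{Preliminaries}
Put $M:=\Q(\zeta_8)\subseteq\mathbb C$, $\varpi:=i\sqrt2$ and $F:=\Q(\varpi)$. The conjugate of $w\in M$ over $F$ is written $w'$. Elements and ideals are \emph{odd} if they are coprime to $2$. We write $\N$ for the absolute norm and $\tau$, $\tau_k$ for the divisor functions on ideals. Ideals in the lower entry of a residue symbol are always odd. Before Section \ref{sEnd}, implied constants depend at most on $\epsilon$.

\subsection{Reciprocity}
Each of the fields $E=\Q(i),F,M$ is totally complex, has class number one and has a single prime $\mathfrak t$ above $2$. Let $\langle\cdot,\cdot\rangle$ be the quadratic Hilbert symbol at $\mathfrak t$. If $\alpha\ne0$, and $\beta$ is odd and coprime to $\alpha$, then
\begin{equation}\label{eRec}
\leg{\alpha}{\beta}_E=\langle\alpha,\beta\rangle\leg{\beta}{\alpha_{\mathrm{odd}}}_E,
\end{equation}
where $\alpha_{\mathrm{odd}}$ is the odd part of the ideal $(\alpha)$. Furthermore,
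\begin{equation}\label{eHil}
\langle\alpha,\beta\rangle=1\quad\text{if }\beta\equiv1\bmod4\mathfrak t,\text{ or if }\beta\equiv1\bmod4\text{ and }v_{\mathfrak t}(\alpha)\text{ is even}.
\end{equation}
If one entry of a residue symbol or Hilbert symbol lies in a subfield containing the relevant roots of unity, then the symbol may be computed in that subfield, after replacing the other entry by its relative norm. We use this without comment.

We also use quartic reciprocity in $M$, see \cite[Theorem 2.2]{K}. For odd $\alpha$ and $\beta$, the symbols $(\alpha/\beta)_4$ and $(\beta/\alpha)_4$ differ by a root of unity that depends only on $\alpha$ and $\beta$ modulo a fixed power of $2$. If $\alpha$ is fixed and has no odd prime factor, then $(\alpha/\beta)_4$ depends only on $\beta$ modulo a power of $2$.

\subsection{Character sums}
In this subsection $E$ is $F$ or $M$.

\begin{lemma}\label{lLS}
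Let $m$ run over non-zero elements of $O_E$ of norm at most $U$, with $O(1)$ generators of each ideal. If $|b_\fn|\le1$, then
\[
\sum_m\Big|\sum_{\N\fn\le V}b_\fn\leg m\fn\Big|\ll(UV)^\epsilon\left(UV^{1/2}+U^{1/2}V\right).
\]
\end{lemma}

\begin{proof}
Suppose first that $m$ and $\fn$ are squarefree. We apply \cite[Theorem 1.1]{GL} to the family of characters in \cite[Section 2]{GL}, which agree with $(m/\cdot)$ up to finitely many fixed twists. It bounds the sum of the squares of the absolute values by $O((UV)^\epsilon(U+V)\sum|b_\fn|^2)$, and Cauchy--Schwarz gives the claim. In general write $m=m_1k^2$ and $\fn=\fn_1\mathfrak l^2$ with $m_1,\fn_1$ squarefree. For fixed $k$ and $\mathfrak l$ we have $(m/\fn)=(m_1/\fn_1)\mathbf1_{(k,\fn)=1}\mathbf1_{(m_1,\mathfrak l)=1}$. Apply the squarefree case and sum over $k$ and $\mathfrak l$.
\end{proof}

\begin{lemma}\label{lSmooth}
For non-zero $m\in O_E$, real $t$ and $V\ge1$ we have
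\[
\sum_\fn\leg m\fn\N\fn^{it}\exp\Big(-\frac{\N\fn}V\Big)\ll\mathbf1_{m\in E^{*2}}\frac V{(1+|t|)^2}+V^\epsilon\left(\N m\,(1+|t|)^4\right)^{1/2+\epsilon}.
\]
\end{lemma}

\begin{proof}
The sum is the inverse Mellin transform of $\Gamma(s)L(s-it,(m/\cdot))$, and the conductor of $(m/\cdot)$ has norm $O(\N m)$. Move the contour to $\mathrm{Re}\,s=\min(\epsilon,1/2)$ and use the convexity bound. A pole is crossed only if $m$ is a square.
\end{proof}

Let $\R(U)$ be the set of $m\in O_E$ whose conjugates all have absolute value at most $U^{1/[E:\Q]}$. Given $0<c\le1$ and a positive integer $L$, a \emph{$c$-partition} is a partition of $\{1,\dots,L\}$ into at most $2L^{1-c}$ arithmetic progressions. Put
\[
\Delta_q(m,\fn):=\max\ \frac1L\sum_P\Big|\sum_{t\in P}\leg{m+qt}\fn\Big|,
\]
where the maximum is over all $c$-partitions and $P$ runs over the parts. The partition is thus allowed to depend on both $m$ and $\fn$.

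\begin{lemma}\label{lShort}
There is an absolute constant $0<\delta_0<1/10$ with the following property. Let $X$ exceed a suitable absolute constant, and let $0<c,\gamma\le1$ satisfy $c\gamma\ge(\log X)^{-1/5}$. Then there is an integer $L$ with $X^{\delta_0c\gamma^2}\le L\le X^{\gamma/100}$ such that
\[
\sum_{m\in\R(U)}\sum_{\N\fn\le V}\Delta_q(m,\fn)\ll UVX^{-\delta_0c^2\gamma^2}
\]
for all $U,V\in[X^\gamma,X^2]$ and all positive integers $q\le U^{1/8}$.
\end{lemma}

\begin{proof}
Write $\mathbb E$ for the average over $m$ and $\fn$, and set
\[
r:=\lceil8/c\rceil,\quad k:=\lceil36r/\gamma\rceil,\quad R:=X^{\gamma/(20k)},\quad L:=\lfloor R^{1/15}\rfloor,\quad D:=X^{6r}.
\]
Then $\log R\asymp c\gamma^2\log X$, and the hypothesis on $c\gamma$ gives
\begin{equation}\label{eSizes}
\sqrt{r\log X}=o(\log R),\qquad k^2\log\log X=o(\gamma\log X),\qquad c\log L\gg(\log X)^{3/5}.
\end{equation}
A non-zero $G\in O_E$ of norm $X^{O(r)}$ has $O(r\log X)$ prime factors. Therefore
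\begin{equation}\label{ePi}
\sum_{\fe\mid G,\ \fe\text{ squarefree}}\N\fe^{-1/2}\le\exp\left(O(\sqrt{r\log X})\right)=R^{o(1)}.
\end{equation}

\emph{Step 1: few characters have large sums.} Let $d$ run over squarefree representatives in $O_E$ for $E^*/E^{*2}$ with $\N d\le D$. Put $S_d(Y):=\sum_{\N\fn\le Y}(d/\fn)$, and call $d$ \emph{bad} if $|S_d(Y)|>V/R$ for some $Y\le V$. By duality and Lemma \ref{lSmooth} with $\epsilon=1/2$, we have for all $b_\fn$
\[
\sum_d\Big|\sum_{\N\fn\le V^k}b_\fn\leg d\fn\Big|^2\ll\left(V^k+V^{k/2}D^3\right)\sum|b_\fn|^2\ll V^k\sum|b_\fn|^2.
\]
We apply this to $S_d(Y)^k$. Then $|b_\fn|^2\le\tau_{k^2}(\fn)$, so $\sum|b_\fn|^2\le V^k(Ck\log X)^{k^2}$ with $C$ absolute. A subinterval of $[0,V]$ of length $H$ contains the norms of $O(H+V^{3/4})$ ideals. So every bad $d$ has $|S_d(Y)|>V/(2R)$ at one of $O(R)$ fixed points $Y$. By (\ref{eSizes}), the number of bad $d$ is
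\[
\ll R(2R)^{2k}(Ck\log X)^{k^2}\ll X^{\gamma/5}.
\]

\emph{Step 2: correlations.} Let $t_1,\dots,t_{2r}\in\{1,\dots,L\}$ with $t_1\ne t_j$ for all $j>1$, and put $f(m):=\prod_j(m+qt_j)$. We claim that
\begin{equation}\label{eCorr}
\Big|\mathbb E\leg{f(m)}\fn\Big|\le R^{-1/3}.
\end{equation}
Each factor of $f(m)$ lies in $\R(16U)$. So, apart from at most $2r$ zeros of $f$, we can write $f(m)=dl^2$ with $d$ as in Step 1 and $l\in O_E$ non-zero. If $d$ is not bad, we detect $(\fn,l)=1$ by M\"obius inversion and get from (\ref{ePi})
\[
\sum_{\N\fn\le V}\leg{f(m)}\fn\ll\sum_{\fe\mid l,\ \fe\text{ squarefree}}\min\Big(\frac VR,\frac V{\N\fe}\Big)\le VR^{-1/2+o(1)}.
\]
Now fix a bad $d$. If $f(m)=dl^2$, then every prime dividing $m+qt_1$ to an odd power divides $G:=dq\prod_{j>1}(t_j-t_1)$. By (\ref{ePi}) this leaves $U^{1/2}R^{o(1)}$ choices for the ideal $(m+qt_1)$, and each has $O(\log X)$ generators in $\R(16U)$. So the proportion of $m$ that lead to a bad $d$ is $O(X^{-\gamma/4})$. This proves (\ref{eCorr}).

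\emph{Step 3: all progressions at once.} Put $J:=\lceil L^{c/2}\rceil$, so that $J^r\le L^5\le R^{1/3}$. For a progression $P\subseteq\{1,\dots,L\}$ of length $J$, let $\sigma_P$ be the mean of $((m+qt)/\fn)$ over $t\in P$. At most $r^{2r}J^r$ tuples in $P^{2r}$ have no entry that occurs exactly once. Hence (\ref{eCorr}) gives $\mathbb E\,\sigma_P^{2r}\le2r^{2r}J^{-r}$. There are at most $L^2$ choices for $P$, so H\"older's inequality yields
\[
\mathbb E\max_P|\sigma_P|\ll L^{1/r}rJ^{-1/2}\le rL^{-c/8}.
\]
Finally, cut each part of a $c$-partition into progressions of length $J$ and fewer than $J$ further points. This shows that $\Delta_q(m,\fn)\le\max_P|\sigma_P|+2JL^{-c}$. By (\ref{eSizes}) we have $r\le L^{c/16}$, and the lemma follows.
\end{proof}

\subsection{Nilsequences}
Let $0<c\le1\le K$. We call $\Phi:\Z\to\mathbb C$ \emph{$(c,K)$-flat} if $|\Phi|\le1$ and the following holds. For every $L$ and all $P_1,P_2\in\Z[t]$ of degree at most $4$, there is a $c$-partition of $\{1,\dots,L\}$ such that $\Phi\circ P_1$ and $\Phi\circ P_2$ vary by at most $KL^{-c}$ on each part.

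\begin{lemma}\label{lFlat}
A nilsequence as in Theorem \ref{tNil} is $(c,K)$-flat with $c=(2d)^{-C}$ and $K=(2A)^{(2d)^C}$, where $C$ depends only on $s$.
\end{lemma}

\begin{proof}
Write $\Phi(n)=f(g(n)\Gamma)$, where $g$ is polynomial for a filtration $(G_j)$ of degree $s$. The Taylor expansion of $g$ shows that $g\circ P_1$ and $g\circ P_2$ are polynomial for the filtration $(G_{\lceil j/4\rceil})$. This has degree $4s$ and the same Mal'cev basis. For two such sequences, \cite[Lemma 2.1]{LSS2} provides a $c$-partition with $c=(2d)^{-O_s(1)}$ such that both orbits have diameter at most $(2A)^{(2d)^{O_s(1)}}L^{-c}$ on each part.
\end{proof}

\section{The sieve}
We use Vinogradov's method in a form that keeps the average over the moduli in the sums of type I.

\begin{prop}\label{pSieve}
Let $|b_\fn|\le1$ be indexed by the ideals of $O_M$, and let $2\le Z\le X^{1/3}$. Put
\[
\mathcal A:=\max_{Y\le X}\sum_{\N\fd\le Z}\Big|\sum_{\N\fn\le Y,\ \fd\mid\fn}b_\fn\Big|,\qquad
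\mathcal B:=\sup\Big|\sum_{\N\fm\le2U}\ \sum_{\N\fn\le X/U}\alpha_\fm\beta_\fn b_{\fm\fn}\Big|,
\]
where the supremum is over $Z\le U\le X/Z$, $|\alpha_\fm|\le\tau(\fm)$ and $|\beta_\fn|\le1$. Then
\[
\sum_{\N\fn\le X}\Lambda(\fn)b_\fn\ll(Z+\mathcal A+\mathcal B)(\log X)^3.
\]
\end{prop}

\begin{proof}
Vaughan's identity reads $\Lambda=\Lambda_\le+\mu_\le*\log-(\mu_\le*\Lambda_\le)*1+(\mu_>*1)*\Lambda_>$, where the subscripts compare the norm with $Z$. The first term contributes $O(Z)$, and the second $O(\mathcal A\log X)$ by partial summation. In the third term, $\mu_\le*\Lambda_\le$ is at most $\log X$ in absolute value and is supported on norms at most $Z^2\le X/Z$. Its part of norm at most $Z$ contributes $O(\mathcal A\log X)$. We split its remaining part, and the fourth term, into dyadic ranges. Removing the condition $\N\fm\fn\le X$ by Perron's formula then gives $O(\mathcal B(\log X)^3)$.
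\end{proof}

\section{Definition of the sequence}
Define
\[
\W:=\{x+iy: x,y\in O_F,\ x\text{ odd},\ 2\mid y\},\qquad\kappa(x+iy):=\leg yx_F.
\]
The set $\W$ is the preimage in $O_M$ of a subgroup of $(O_M/4)^*$. We have $\kappa(w)\ne0$ exactly when $w$ and $w'$ are coprime. In rational coordinates, $\W$ consists of the elements
\begin{equation}\label{eCoord}
w=(a+bi)+(c+di)\sqrt2\quad\text{with $a$ odd and $b,c$ even},
\end{equation}
and then $x=a+d\varpi$ and $y=b-c\varpi$. Every odd ideal has a generator in $\W$. Indeed, multiplying a generator by a power of $\zeta_8$ makes $a,b,c,d$ integral with $a$ odd and $b$ even, and multiplying by $1+\sqrt2$ then changes the parity of $c$.

The next lemma has counterparts for $\Z[i]$ in \cite{FI} and for $\Z[\sqrt2]$ in \cite{Mi}.

\begin{lemma}\label{lMult}
For $w_1=x_1+iy_1$ and $w_2=x_2+iy_2$ in $\W$ we have
\[
\kappa(w_1w_2)=\langle x_1,x_2\rangle_F\,\kappa(w_1)\kappa(w_2)\leg{w_2'}{w_1}_M.
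\]
\end{lemma}

\begin{proof}
Put $w_3:=w_1w_2=x_3+iy_3$ and $n:=x_1^2+y_1^2$. Both sides vanish unless $w_3$ and $w_3'$ are coprime, so assume that they are. Unmarked symbols are taken in $F$. If $y_2=0$, then $w_2=\pm1$ and the claim follows from (\ref{eRec}). So let $y_2\ne0$. Modulo $w_1$ we have $w_1'\equiv2x_1$ and $w_3'\equiv2x_3$. Since $n\equiv x_1^2\bmod4$, we get
\begin{equation}\label{eKernel}
\leg{w_2'}{w_1}_M=\leg{x_1x_3}n=\leg n{x_1x_3}=\leg n{x_3}.
\end{equation}
Let $k$ be a greatest common divisor of $x_1$ and $y_2$, and write $x_1=kr$, $y_2=ks$, $x_3=kz$. Then
\[
z=rx_2-y_1s,\qquad ry_3-y_1z=sn,
\]
and $r,s,z$ are pairwise coprime. We have $2\mid s$ and $z\equiv rx_2\bmod2s$. Hence (\ref{eRec}) and (\ref{eHil}) give
\[
\leg sz=\leg s{rx_2},\qquad\leg rz=\langle r,rx_2\rangle\leg{-y_1s}r=\langle r,x_2\rangle\leg{y_1s}r.
\]
It follows that
\begin{align*}
\leg{y_3}z&=\leg{rsn}z=\langle r,x_2\rangle\leg{y_1}r\leg s{x_2}\leg nz,\\
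\leg{y_3}k&=\leg{x_2y_1}k=\langle k,x_2\rangle\leg{y_1}k\leg k{x_2}\leg nk,
\end{align*}
where we used $(n/k)=1$. Multiply these two equations and insert (\ref{eKernel}).
\end{proof}

\begin{prop}\label{pCrit}
There is a function $\lambda:\W\to\{0,\pm1,\pm i\}$, periodic modulo a power of $2$, such that $e_p=\lambda(w)\kappa(w)$ for every $w\in\W$ of prime norm $p$.
\end{prop}

\begin{proof}
Write $w=\alpha+\beta\sqrt2=x+iy$ as in (\ref{eCoord}). Since $\N w$ is prime, $(\alpha,\beta)=1$ and $(x,y)=1$. We have $w\bar w=u+2t\sqrt2$, where $u:=|\alpha|^2+2|\beta|^2$ and $t:=ac+bd$. Here $t$ is even, non-zero and coprime to $u$. Put $g:=u+2t$, which is positive. The criteria of Hasse and of Leonard and Williams \cite{LW}, in the form given in \cite[Section 4]{K}, say that $e_p=0$ if $g\equiv3\bmod4$, and that otherwise
\[
e_p=\leg gw_4\leg{2(u+4t)}g.
\]
Now $g\equiv u\equiv1+2d\bmod4$. So we put $\lambda(w):=0$ for odd $d$, and assume from here on that $d$ is even. We write $\sim$ for equality up to a fourth root of unity that depends only on $w$ modulo a fixed power of $2$.

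Since $u+4t\equiv-u\bmod g$, quadratic reciprocity gives $(2(u+4t)/g)\sim(t/u)$. Modulo $w$ we have $u+2t\sqrt2\equiv0$ and $u-2t\sqrt2=(\alpha-\beta\sqrt2)w'\equiv4\alpha x$. Hence $g\equiv(2-\sqrt2)\alpha x\bmod w$, and quartic reciprocity yields
\[
\leg gw_4\sim\leg w\alpha_4\leg wx_4\sim\leg\beta\alpha_4\leg yx_4.
\]
We lower these symbols as in \cite{KM2}. The first equals the quadratic symbol $(\beta/\alpha)_{\Q(i)}$. The second equals $1$. Indeed, a prime of $F$ that splits in $M$ contributes two complex conjugate values, while an inert prime has norm $q\equiv3\bmod4$, and then $q-1$ divides $(q^2-1)/4$. Thus
\begin{equation}\label{eTwo}
e_p\sim\leg\beta\alpha_{\Q(i)}\leg tu.
\end{equation}

Put $\ell:=\gcd(a,b)$, $\alpha_1:=\alpha/\ell=a_1+b_1i$ and $P:=|\alpha_1|^2$. Write $\beta\bar\alpha_1=t_1+s_1i$, so that $t=\ell t_1$. Modulo $\alpha_1$ we have $\beta\bar\alpha_1\equiv2t_1$ and $\bar\alpha_1\equiv2a_1$. As $P\equiv u\equiv1\bmod4$, we find
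\[
\leg\beta\alpha_{\Q(i)}=\leg{|\beta|^2}\ell\leg{a_1t_1}P=\leg{|\beta|^2}\ell\leg{t_1}P,\qquad\leg\ell u=\leg{2|\beta|^2}\ell.
\]
So the right hand side of (\ref{eTwo}) is $(2/\ell)(t_1/Pu)$.

Next consider $\bar\alpha_1w=x^*+iy^*\in\W$, where $x^*=\ell P+s_1\varpi$ and $y^*=-t_1\varpi$. We have $|x^*|^2=Pu-2t_1^2\equiv Pu\bmod4t_1$, so $(t_1/Pu)=(t_1/x^*)_F$. Also $(2/\ell)=(-\varpi/\ell)_F$. Therefore
\[
e_p\sim\leg{-\varpi}{\ell x^*}_F\kappa(\bar\alpha_1w)\sim\kappa(\bar\alpha_1w),
\]
because $\ell x^*=a^2+b^2+(ad-bc)\varpi$. Finally we apply Lemma \ref{lMult} to $\bar\alpha_1$ and $w$. We have $\kappa(\bar\alpha_1)=(-b_1/a_1)_F=1$, and $\langle a_1,x\rangle_F=1$ since $|x|^2\equiv1\bmod8$. The remaining factor is
\[
\leg{w'}{\bar\alpha_1}_M=\leg{-2\bar\beta^2}{\bar\alpha_1}_{\Q(i)}=\leg{-2}{a^2+b^2}\sim1.
\]
Hence $e_p\sim\kappa(w)$.
\end{proof}

Fix a power of two $Q\ge16$ that is a period of $\lambda$, and put $[w]:=\lambda(w)\kappa(w)$. Let $\eta_1>1$ be a power of $1+\sqrt2$ with $\eta_1\equiv1\bmod Q$. Lemma \ref{lMult} gives $[\eta_1w]=\kappa(\eta_1)[w]$, so $[w]$ is invariant under $\eta:=\eta_1^2$. Let $r_0$ be the index of $\eta^\Z$ in $\W\cap O_M^*$, and define
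\[
a_\fn:=\frac1{r_0}\sum_{w\in\W/\eta^\Z,\ (w)=\fn}[w].
\]
Then $|a_\fn|\le1$, and $a_\fn=0$ unless $\fn$ is odd. If $e_p\ne0$, then $p$ splits completely in $M$. So Proposition \ref{pCrit} gives, for any $|\Phi|\le1$,
\begin{equation}\label{ePrimes}
\sum_{\N\fn\le X}\Lambda(\fn)a_\fn\Phi(\N\fn)=4\sum_{p\le X}e_p\Phi(p)\log p+O(X^{1/2}\log X).
\end{equation}

We record two more formulas. For each odd $\fm$ choose a generator $m\in\W$ whose conjugates are $O(\N\fm^{1/4})$. Lemma \ref{lMult} and a division into classes modulo $Q$ give $O(1)$ functions $f_j,g_j$, bounded by $1$, such that for odd $\fm$ and $\fn$
\begin{equation}\label{eSep}
a_{\fm\fn}=\leg{m'}\fn_M\sum_jf_j(\fm)g_j(\fn).
\end{equation}
Next, fix a smooth function $\omega$ with compact support in $(1,\infty)$ such that $\sum_{j\in\Z}\omega(\rho|\eta/\eta'|^j)=1$ for all $\rho>0$. For every finitely supported function $G$ we then have
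\begin{equation}\label{eUnfold}
\sum_{\fd\mid\fn}a_\fn G(\N\fn)=\frac1{r_0}\sum_{w\in\W,\ \fd\mid w}[w]\,\omega(|w/w'|)\,G(\N w).
\end{equation}
Every $w=x+iy$ that occurs here has $|x|,|y|\ll\N w^{1/4}$.

\section{Sums of type I}
We first treat the untwisted sums. Fix a smooth function $W$ that is supported in $[1/8,4]$ and equals $1$ on $[1/4,2]$. For $1\le D,Y\le X$ and real $t$, put
\[
A_t(D):=\sum_{D\le\N\fd<2D}\Big|\sum_{\fd\mid\fn}a_\fn W(\N\fn/Y)\N\fn^{it}\Big|.
\]

\begin{lemma}\label{lPoisson}
With $T:=1+|t|$ we have $A_t(D)\ll(XT)^\epsilon\left(DTX^{1/2}+X^{3/4}\right)$.
\end{lemma}

\begin{proof}
Apply (\ref{eUnfold}) and fix the classes $x_0,y_0$ of $x,y$ modulo $Q$, so that $\lambda(w)$ is constant. Only odd $\fd$ coprime to $\fd'$ contribute. For these, $O_M/\fd\cong O_F/f$, where $f$ generates the relative norm of $\fd$. The condition $\fd\mid w$ becomes $y\equiv\nu x\bmod f$ for some $\nu$ depending on $\fd$, and we may assume $(x,f)=1$. We retain the condition $|x|\ll X^{1/4}$ and remove $W$ by Mellin inversion. This only shifts $t$, with a rapidly decaying weight. So it suffices to bound the sum over $\fd$ of the absolute value of
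\[
\sum_{\substack{|x|\ll X^{1/4},\ (x,f)=1\\x\equiv x_0\bmod Q}}|x|^{4it}\sum_{\substack{y\equiv\nu x\bmod f\\y\equiv y_0\bmod Q}}\leg yxV_t\Big(\frac yx\Big),\qquad
V_t(z):=\omega\Big(\Big|\frac{1+iz}{1-iz}\Big|\Big)|1+z^2|^{2it}.
\]

The lattice $O_F$ is self-dual for $\psi(z):=\exp(2\pi i\,\mathrm{Im}(z)/\sqrt2)$. Put $\widehat V_t(\xi):=\int_{\mathbb C}V_t(z)\psi(-\xi z)\,dz$, with the Haar measure for which $O_F$ has covolume $1$. The support of $V_t$ is compact and avoids $\pm i$ and the real axis. The Hessian determinant of $\log|1+z^2|$ is $-4|1-z^2|^2|1+z^2|^{-4}$, so it does not vanish there. Stationary phase and integration by parts therefore give
\begin{equation}\label{ePhase}
\widehat V_t(\xi)\ll T^{-1}(1+|\xi|/T)^{-10}.
\end{equation}

Write $x=x_1k^2$ with $x_1$ squarefree. Then $(y/x)=(y/x_1)\sum_{l\mid(k,y)}\mu(l)$, and only $l$ coprime to $x_1$ contribute. Fix $k$ and $l$, and apply Poisson summation to $y$ modulo $x_1lfQ$. By the Chinese remainder theorem, the sum over $y$ becomes
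\[
\frac{|k|^4G(x_1)}{|lfQ|^2}\sum_{h\in O_F}\leg{hlfQ}{x_1}\psi\Big(\frac{h\nu k^2(lQ)^{-1}}f\Big)\psi\Big(\frac{hy_0(x_1lf)^{-1}}Q\Big)\widehat V_t\Big(\frac{hk^2}{lfQ}\Big).
\]
Here the inverses are taken modulo the denominators, and $G(x_1):=\sum_{y\bmod x_1}(y/x_1)\psi(y/x_1)$ has absolute value $|x_1|\ll X^{1/4}|k|^{-2}$. The class of $x_1$ modulo $Q$ is determined by $x_0$ and $k$. So the last three factors do not depend on $x_1$.

The term $h=0$ vanishes unless $x_1=\pm1$. It is then $O(X^{1/2}/D)$. There are $O(X^{1/4+\epsilon})$ pairs $(k,l)$ and $O(D)$ ideals $\fd$, so these terms contribute $O(X^{3/4+\epsilon})$.

For $h\ne0$ we move the sum over $x_1$ inside; the residue symbol enforces $(x_1,lf)=1$. Consider the terms for which the argument of $\widehat V_t$ has absolute value at most $2^jT$. We apply Lemma \ref{lLS} with $m=hf$ and $\fn=(x_1)$, so that
\[
U\asymp4^jD^2T^2|l|^2|k|^{-4},\qquad V\asymp X^{1/2}|k|^{-4}.
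\]
Each $m$ arises from $O(U^\epsilon)$ pairs $(\fd,h)$. Summing over $j\ge0$ with the help of (\ref{ePhase}), we obtain
\[
\ll(XT)^\epsilon\,\frac{|k|^2X^{1/4}}{|l|^2DT}\cdot\frac{D^2T^2|l|^2X^{1/4}+DT|l|X^{1/2}}{|k|^6}\ll(XT)^\epsilon\,\frac{DTX^{1/2}+X^{3/4}}{|k|^4}.
\]
The sum over $k$ and $l\mid k$ converges.
\end{proof}

For large $|t|$ it is better to average over $t$.

\begin{lemma}\label{lHybrid}
For every interval $I$ of length $T\in[1,X]$ we have
\[
\frac1T\int_IA_t(D)\,dt\ll X^\epsilon\left(X(DT)^{-1/2}+DTX^{1/2}\right).
\]
\end{lemma}

\begin{proof}
Put $V:=4X/D$. We use (\ref{eSep}) and remove $W$ as before, which translates $I$. It remains to bound
\[
\Sigma:=\sum_{\N\fn\le V}\Big|\sum_{D\le\N\fd<2D}\int_I\vartheta(\fd,t)\leg{d'}\fn\N\fn^{it}\,dt\Big|,
\]
where $d$ is the chosen generator of $\fd$ and $|\vartheta|\le1$. Apply Cauchy--Schwarz, insert the weight $\exp(-\N\fn/V)$, expand the square and use Lemma \ref{lSmooth}. Only $O(D^{1+\epsilon})$ pairs $\fd_1,\fd_2$ have a square product. Hence $\Sigma^2\ll X^\epsilon V(VDT+D^3T^4)$, as required.
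\end{proof}

\begin{prop}\label{pI}
For $Y\le X$ we have $\sum_{\N\fd\le X^{1/3}}\big|\sum_{\N\fn\le Y,\ \fd\mid\fn}a_\fn\big|\ll X^{5/6+\epsilon}$.
\end{prop}

\begin{proof}
It suffices to treat the ranges $Y/2<\N\fn\le Y$ and $D\le\N\fd<2D$, with $Y\ge2$ and $D\le X^{1/3}$. Choose a smooth $W_1$, supported in $[1/4,2]$, such that $W_1(n/Y)=\mathbf1_{Y/2<n\le Y}$ for all integers $n$. We can arrange that its Mellin transform at $it$ is $O(\min(1,|t|^{-1},Xt^{-2}))$. As $W_1=W_1W$, our sum is
\[
\ll\int_{-\infty}^\infty\min(1,|t|^{-1},Xt^{-2})A_t(D)\,dt.
\]
Put $T:=X^{1/3}/D$. Use Lemma \ref{lPoisson} for $|t|\le T$. Cut the remaining range into intervals of length $T$, and use Lemma \ref{lHybrid} on each.
\end{proof}

We turn to the twisted sums. In the next proposition and in Proposition \ref{pIItw}, $X$ is large and $\Phi$ is $(c,K)$-flat with $c\gg(\log X)^{-1/16}$.

\begin{prop}\label{pItw}
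For $Y\le X$ and $\N\fd\le X^{1/20}$ we have
\[
\sum_{\N\fn\le Y,\ \fd\mid\fn}a_\fn\Phi(\N\fn)\ll KX^{1-\delta_0c^2/4}.
\]
\end{prop}

\begin{proof}
Take $L$ from Lemma \ref{lShort} with $E=F$ and $\gamma=1/2$. Put $q:=Q\N\fd$ and $\Omega(w):=\omega(|w/w'|)\mathbf1_{\N w\le Y}$. For $1\le t\le L$, the translation $w\mapsto w+iqt$ preserves $\W$, the function $\lambda$ and the condition $\fd\mid w$. The function $\Omega$ is a dilate of a fixed function that is smooth away from the origin and a compact piece of hypersurface. Its gradient is $O(1/|w|)$ there, so $\sum_w|\Omega(w+iqt)-\Omega(w)|\ll qLX^{3/4}$.

We make this translation in (\ref{eUnfold}) and average over $t$. This bounds our sum by
\[
\ll qLX^{3/4}+\sum_{|x|,|y|\ll X^{1/4}}\frac1L\Big|\sum_{t=1}^L\leg{y+qt}x_F\Phi\big(\N(x+iy+iqt)\big)\Big|.
\]
The argument of $\Phi$ is an integer polynomial of degree $4$ in $t$. By flatness, each summand is at most $\Delta_q(y,(x))+KL^{-c}$. Now apply Lemma \ref{lShort} with $U,V\asymp X^{1/2}$.
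\end{proof}

\section{Sums of type II}
For $|\alpha_\fm|\le\tau(\fm)$, $|\beta_\fn|\le1$ and $UV=X$, put
\[
B_\Phi(U,V):=\sum_{\N\fm\le2U}\sum_{\N\fn\le V}\alpha_\fm\beta_\fn a_{\fm\fn}\Phi(\N\fm\fn).
\]

\begin{prop}\label{pII}
If $U,V\ge X^{1/3}$, then $B_1(U,V)\ll X^{5/6+\epsilon}$.
\end{prop}

\begin{proof}
Combine (\ref{eSep}), the divisor bound and Lemma \ref{lLS} for $E=M$.
\end{proof}

\begin{prop}\label{pIItw}
Put $\gamma:=\delta_0c^2/8$. If $U,V\ge X^\gamma$, then
\[
B_\Phi(U,V)\ll KX^{1-\delta_0c^2\gamma^2/4}(\log X)^3.
\]
\end{prop}

\begin{proof}
Since $c\gamma\gg(\log X)^{-3/16}$, Lemma \ref{lShort} applies with $E=M$ and provides $L$. We insert (\ref{eSep}) and apply Cauchy--Schwarz to the sum over $\fm$. By positivity we may replace the set of elements $m'$ by all of $\R(CU)$, for an absolute constant $C$. This gives
\[
|B_\Phi(U,V)|^2\ll U(\log X)^3\sum_{\N\fn_1,\N\fn_2\le V}\Big|\sum_{m\in\R(CU)}\leg m{\fn_1\fn_2}\Phi(\N m\,\N\fn_1)\overline{\Phi(\N m\,\N\fn_2)}\Big|.
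\]
Replace $m$ by $m+t$ and average over $1\le t\le L$. We use flatness for the two polynomials $\N(m+t)\N\fn_j$. It shows that the inner sum is at most
\[
\sum_{m\in\R(CU)}\Delta_1(m,\fn_1\fn_2)+O\left(KUL^{-c}+LU^{3/4}\right).
\]
The error term is $O(KUX^{-\delta_0c^2\gamma^2})$. As $\Delta_1\le1$, Cauchy--Schwarz and Lemma \ref{lShort} give
\[
\sum_{m\in\R(CU)}\sum_{\N\fn\le V^2}\tau(\fn)\Delta_1(m,\fn)\ll UV^2(\log X)^{3/2}X^{-\delta_0c^2\gamma^2/2},
\]
and the proposition follows.
\end{proof}

\section{Proofs of the main results}\label{sEnd}

\begin{proof}[Proof of Theorem \ref{tPower}]
Apply Proposition \ref{pSieve} to $a_\fn$ with $Z=X^{1/3}$, and insert Propositions \ref{pI} and \ref{pII}. Then use (\ref{ePrimes}) and partial summation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tNil}]
Let $\Phi$ be $(c,K)$-flat with $c\ge(\log X)^{-1/16}$. Apply Proposition \ref{pSieve} to $a_\fn\Phi(\N\fn)$ with $Z=X^{\delta_0c^2/8}$. Proposition \ref{pItw} gives $\mathcal A\ll KX^{1-\delta_0c^2/8}$, and Proposition \ref{pIItw} bounds $\mathcal B$. The same argument works with $X$ replaced by any number in $[X^{1/2},X]$. Powers of $\log X$ are harmless, since $c^6\log X\ge(\log X)^{5/8}$. So (\ref{ePrimes}) and partial summation give
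\begin{equation}\label{eFlat}
\sum_{p\le X}e_p\Phi(p)\ll KX^{1-\delta_1c^6},
\end{equation}
where $\delta_1>0$ and the implied constant are absolute. Together with Lemma \ref{lFlat}, this proves the first assertion.

For the second we use \cite[Theorem 1.2]{LSS1}. It states that if $|f|\le1$ and $\|f\|_{U^{s+1}[X]}\ge\exp(-H)$ with $H\ge2$, then
\[
\Big|\sum_{n\le X}f(n)\Phi(n)\Big|\ge X\exp(-H^{O_s(1)})
\]
for a nilsequence $\Phi$ as in Theorem \ref{tNil} with $d\le H^{O_s(1)}$ and $\log A\le H^{O_s(1)}$. Suppose that the hypothesis holds for $f=e$ and $H=(\log X)^\theta$, where $\theta$ is small in terms of $s$ and $X$ is large. By Lemma \ref{lFlat}, $\Phi$ is $(c,K)$-flat with $c^{-1}$ and $\log K$ at most $(\log X)^{1/16}$. Then (\ref{eFlat}) bounds the correlation by $O\big(X\exp((\log X)^{1/16}-\delta_1(\log X)^{5/8})\big)$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tLinear}]
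The indicator function of $e_n=s_j$ is $(e_n^2+s_je_n)/2$. Multiplying out gives the main term and $2^k-1$ further sums. After relabelling, each of these has the form
\[
S=\sum_{n\in\mathcal K\cap\Z^m}f(\psi_1(n)+b_1)\prod_{j=2}^kf_j(\psi_j(n)),
\]
where $|f_j|\le1$ and $f$ is the restriction of $e$ to $[1,CX]$ for a constant $C$. We bound $S$ by the usual generalized von Neumann argument.

Choose an integer $A\ne0$ and $v_0,\dots,v_k\in\Z^m$ with $\psi_1(v_j)=A$ for all $j$, and $\psi_j(v_j)=0$ for $j\ge2$. Put $s:=k+1$. Replace $n$ by $n+\sum_jh_jv_j$ and average over $1\le h_j\le H$, where $H\le X$ is an integer. By convexity this changes $S$ by $O(HX^{m-1})$. The factor $f_j$ does not depend on $h_j$, and $\psi_1$ takes each value $O(X^{m-1})$ times. So Cauchy--Schwarz in each $h_j$, followed by H\"older's inequality in $n$, gives
\[
\frac S{X^m}\ll\frac HX+\Big(\frac1X\sum_{x\in\Z}\sum_{u\in\Z^s}\phi(u_0)\cdots\phi(u_k)\prod_{\varepsilon\in\{0,1\}^s}f(x+\varepsilon\cdot u)\Big)^{1/2^s},
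\]
where $\phi$ is the distribution of $A(h-h')$ for independent uniform $h,h'\in\{1,\dots,H\}$.

The Fourier transform of $\phi$ is non-negative and has integral $1/H$. We expand each factor $\phi(u_j)$ and absorb the resulting linear phases into the copies of $f$, which does not change their $U^s$-norms. The Gowers--Cauchy--Schwarz inequality then yields
\[
\frac S{X^m}\ll\frac HX+\frac XH\|f\|_{U^s[CX]}.
\]
By Theorem \ref{tNil} the norm is $O(\exp(-(\log X)^\theta))$. Take $H=\lceil X\exp(-(\log X)^\theta/2)\rceil$ and decrease $\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cGaps}]
Theorem \ref{tNil} for linear phases gives $\sum_{p\le X,\ p\equiv a\bmod q}e_p\ll X^{1-\delta}$, uniformly in $a$ and $q$. The field $\Q(\zeta_8,\sqrt{1+i})$ is ramified only at $2$. So by Murty and Murty \cite{MM} there is $\vartheta>0$ such that, for every $A$,
\[
\sum_{\substack{q\le X^\vartheta\\q\text{ odd}}}\max_{(a,q)=1}\max_{Y\le X}\Big|\sum_{\substack{p\le Y\\p\equiv a\bmod q}}e_p^2-\frac{\pi(Y)}{8\varphi(q)}\Big|\ll_A\frac X{(\log X)^A}.
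\]
We may assume $\vartheta<\delta$. The same estimate then holds for the indicator function $(e_p^2+e_p)/2$ of $\mathcal P:=\{p:16\mid h(-p)\}$, with $16$ in place of $8$. This verifies Hypothesis 1 of Maynard \cite{Ma} for the set of all positive integers, the set $\mathcal P$, $B=2$ and any fixed admissible tuple $n+h_1,\dots,n+h_k$. By \cite[Theorem 3.1]{Ma}, if $k$ is large, then $\gg\log k$ members of the tuple lie in $\mathcal P$ for infinitely many $n$.
\end{proof}

\end{document}
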